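\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\E{\mathbb E}\def\P{\mathbb P}\def\F{\mathbb F}
\def\H{\mathcal H}\def\T{\mathcal T}
\def\e{\varepsilon}\def\g{\gamma}\def\f{\varphi}
\def\Sp{\operatorname{Sp}}\def\SL{\operatorname{SL}}
\def\dist{\operatorname{dist}}\def\vol{\operatorname{vol}}
\def\supp{\operatorname{supp}}\def\Im{\operatorname{Im}}
\def\tors{\mathrm{tors}}

\begin{document}
\title{The relative Lehmer problem for abelian schemes with big monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-torsion point on an abelian variety of dimension $g\ge2$
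over the function field of a complex curve has N\'eron--Tate height at least
$cD^{-1/g-\e}$, where $D$ is its degree over the field generated by all
torsion points, provided that the monodromy has finite index in the
symplectic group. Up to $\e$, this is the function field form of David's
relative Lehmer conjecture for these varieties. In particular, the height is
bounded away from zero on the non-torsion points defined over the torsion
field.
\end{abstract}

\maketitle

\section{Introduction}
Let $A$ be a polarized abelian variety of dimension $g$ over the function
field $K$ of a complex curve, and let $\hat h$ be the N\'eron--Tate height on
$A(\bar K)$. Put $K_\tors=K(A_\tors)$ and
$$
   D(P)=[K_\tors(P):K_\tors].
$$
Dividing a point by $n$ divides its height by $n^2$ and multiplies $D(P)$ by
at most $n^{2g}$. The relative Lehmer conjecture, formulated by David over
number fields (see~\cite{Ra}), predicts that there is no faster way to make
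the height small. Over $K$ it reads:

\begin{conjecture}\label{conj}
If $A$ is geometrically simple and not isotrivial, there is $c>0$ such that
$\hat h(P)\ge cD(P)^{-1/g}$ for every non-torsion $P\in A(\bar K)$.
\end{conjecture}

Over number fields, such a bound is known up to logarithmic factors for
$\mathbb G_m$ by Amoroso and Zannier~\cite{AZ}, and for abelian varieties with
complex multiplication by Carrizosa~\cite{Ca}, following David and
Hindry~\cite{DH}. Habegger~\cite{Ha} proved the case $D(P)=1$ for elliptic
curves over $\Q$.

Over function fields, the published bounds known to us involve the larger
degree $d=[K(P):K]$. They are of order $d^{-2}$ for elliptic curves~\cite{Si}
and, conditionally, for some abelian surfaces~\cite{LS}. For simple abelian
varieties with a place of stable bad reduction, Looper~\cite{Lo} obtains
$d^{-2g-3}(\log d)^{-2g}$. The Lang--Silverman bounds of~\cite{LY,GG} depend
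on the genus or gonality of $K(P)$. None of these gives a positive lower bound
over $K_\tors$.

Extend $A$ to an abelian scheme over a smooth affine curve $U$. We say that
$A$ has \emph{big monodromy} if the image $\Gamma$ of $\pi_1(U)$ has finite
index in the symplectic group of the lattice $H_1(A_x,\Z)$. This holds, for
example, for the Jacobian of a general pencil of plane curves of degree at
least $4$~\cite{Be}. In this paper, we prove the following:

\begin{theorem}\label{main}
Assume that $g\ge2$ and that $A$ has big monodromy. Then for each $\e>0$ there
is $c>0$ such that every non-torsion $P\in A(\bar K)$ satisfies
$$
   \hat h(P)\ge c\,D(P)^{-1/g-\e}.
$$
\end{theorem}

An abelian group with a discrete norm is free~\cite{St}, so the case $D(P)=1$
gives:

\begin{corollary}
Under the same hypotheses, $\hat h$ is bounded away from zero on the
non-torsion points of $A(K_\tors)$, and $A(K_\tors)/A_\tors$ is free abelian.
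\end{corollary}

To prove Theorem~\ref{main} we regard $P$ as a multivalued normal function and
write it in real coordinates. Its values over a base point form a finite
subset of $Y\times T$, where $T=\R^{2g}/\Z^{2g}$ and $Y$ is a finite
$\Gamma$-set of level structures. The height bounds the failure of this subset
to be invariant under monodromy. The first ingredient shows that if this
failure is well below the mean spacing of the points, then an exactly
invariant object lies nearby.

Regard different fibers of $Y\times T\to Y$ as infinitely far apart. A measure
or function on $Y\times T$ has \emph{size} $N$ if its support has at most $N$
points in each fiber. Two probability measures are
\emph{$(\eta,\kappa)$-close} if they have a coupling for which
$\P(\dist>\eta)\le\kappa$. Call $\mu$ \emph{$(\eta,\kappa)$-invariant} if it is
$(\eta,\kappa)$-close to $s_*\mu$ for each $s$ in a fixed finite symmetric
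generating set $S$.

\begin{theorem}\label{rigid}
Let $\Gamma$ have finite index in $\Sp_{2g}(\Z)$, where $g\ge2$, and let
$0<\e\le1/4$. There are $c,C,N_0>0$, independent of $Y$, with the following
property. Let $N\ge N_0$ and $\eta=N^{-1/(2g)-\e}$. Then every
$(\eta,N^{-\e})$-invariant probability measure of size $N$ on $Y\times T$ is
$(C\eta,N^{-c})$-close to a $\Gamma$-invariant probability measure.
\end{theorem}

Thus most branches of a very small point run close to torsion sections. The
second ingredient is a curvature inequality for the span of vectors of theta
functions. Isolated points saturate this inequality, and close pairs of
distinct points violate it.

\begin{remark}
We do not remove the $\e$ in Theorem~\ref{main}. The proof of
Theorem~\ref{rigid} requires a lattice of higher rank, and does not apply to
$g=1$ or to thin monodromy.
\end{remark}

\begin{remark}
Several of our techniques come from elsewhere. Contraction inequalities like
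\eqref{contract} appear in Eskin--Margulis~\cite{EM}. Propagating a conjugacy
through commuting hyperbolic elements is an idea from the rigidity theorems of
Hurder~\cite{Hu} and Katok--Lewis~\cite{KL}. Repairing an approximate action
by averaging is in the spirit of Kun~\cite{Ku}. Determinants of sections
evaluated at many small points are used for Lehmer bounds in~\cite{Lo}.
\end{remark}

\section{Preliminary Results}

\subsection{Real coordinates}
After a finite extension of $K$ and an isogeny, we may assume that the
polarization is principal and that the local monodromy is unipotent. Locally
on $U$, a point of $A_x$ is $z=\tau a+b$, where $\tau$ is the period matrix
and $v=(a,b)\in V=\R^{2g}$ is defined modulo $\Lambda=\Z^{2g}$. Flat transport
keeps $v$ constant. The Hodge norm is $\|v\|^2=\bar z^t(\Im\tau)^{-1}z$.

Write $dd^c=\frac i{2\pi}\partial\bar\partial$, and put
$$
  \beta=2\pi\,dd^c(a^t\Im\tau\,a),\qquad
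  \omega=-\tfrac12dd^c\log\det\Im\tau,\qquad \Omega=\int_U\omega .
$$
For a holomorphic section $Q$ and a coordinate $x=x_1+ix_2$, we have
$Q^*\beta=\|\partial v/\partial x_1\|^2dx_1\wedge dx_2$. If $Q$ is defined on a
finite branched cover $U'\to U$, then~\cite{CGHX,GV}
\begin{equation}\label{height}
   \frac1{[U':U]}\int_{U'}Q^*\beta=\hat h(Q).
\end{equation}

Near a puncture with coordinate $x$, call $-\log|x|$ the \emph{depth}. Let
$U(R)$ be $U$ with the points of depth greater than $R$ removed. The Schwarz
lemma gives $\int_{U-U(R)}\omega\ll1/R$. By the norm estimates
of~\cite{Sc}, each point of $U(R)$ is joined to a fixed base point by a path
along which flat transport distorts the Hodge norm by a factor $O(R^{1/2})$.

\subsection{The monodromy group}
Let $\Gamma$ be as in Theorem~\ref{rigid}, and fix a Hodge norm on $V$. Write
$\Gamma$ as a quotient of a free group $\F$ whose generators and their
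inverses form $S$. In the application, $\F=\pi_1(U)$.

\begin{lemma}\label{pairs}
Every $\Gamma$-invariant probability measure on $T$ gives mass $O(\rho^{2g})$
to $\{0<\dist(t,0)\le\rho\}$, with a uniform constant.
\end{lemma}
\begin{proof}
Such a measure is a convex combination of Haar measure and uniform measures on
orbits of torsion points~\cite{BFLM}. The group $\Sp_{2g}(\Z)$ is transitive
on points of order $n$, so each $\Gamma$-orbit of them has $\gg n^{2g}$
elements. The ball contains $O((n\rho)^{2g})$ nonzero $n$-torsion points.
\end{proof}

\begin{lemma}\label{walk}
There is $L_0>1$ such that, for each power $L$ of $L_0$, there is a random
word $w\in\F$ of length $O(\log L)$ with the following properties. Its image
$\g\in\Gamma$ has the same law as $\g^{-1}$ and satisfies $\|\g\|\le L$. The
norms of the images of the left factors of $w$ have sum $O(L)$. Finally,
\begin{equation}\label{contract}
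   \E\,\|\g u\|^{-g}\le L^{-g+0.01}\|u\|^{-g}\qquad(0\ne u\in V).
\end{equation}
\end{lemma}
\begin{proof}
By taking independent products, it suffices to treat $L=L_0$. In
$G=\Sp_{2g}(\R)$ let $B=\{\|h\|\le2\}$ and
$a=\operatorname{diag}(RI_g,R^{-1}I_g)$. Take $\g$ uniform in the symmetric
set $\Gamma_R=\Gamma\cap BaB$.

By the Howe--Moore mixing theorem on $\Gamma\backslash G$~\cite{HM},
$$
   \sum_{\g\in\Gamma}\vol\{h\in B:\g ha\in B\}\gg1
$$
for large $R$. Only $\g\in\Gamma_R$ contribute, and each contributes at most
$v_R=\vol(B^2\cap aB^2a^{-1})$. Also $1_{B^3}*1_{aB^4a^{-1}}\ge v_R$ on
$BaB^2a^{-1}$. Hence
$$
   |\Gamma_R|\gg v_R^{-1}\gg\vol(BaB^2)=\vol(B^2aB).
$$

Thicken each $\g$ on the left by a small neighborhood of $1$. This bounds
$\E\|\g u\|^{-g}$ by a constant times the mean of $\|hu\|^{-g}$ over $B^2aB$.
That set is right invariant under $\mathrm U(g)$, which is transitive on the
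unit sphere. For $\|u\|=1$ the mean is therefore
$$
   \ll\int_{\|u'\|=1}\|au'\|^{-g}
   \ll\int_{\xi\in\R^g,\ |\xi|\le1}(R|\xi|+R^{-1})^{-g}\,d\xi
   \ll R^{-g}\log R .
$$
Take $R$ large and $L_0=4R$.
\end{proof}

An element is \emph{hyperbolic} if it has no eigenvalue of modulus $1$.

\begin{lemma}\label{chain}
Some hyperbolic $\g_0\in\Gamma$ is joined to each of its $\Gamma$-conjugates
by a finite chain of hyperbolic elements of $\Gamma$ in which consecutive
terms commute.
\end{lemma}
\begin{proof}
Consider the graph whose vertices are the hyperbolic elements of $\Sp(V_\Q)$
that preserve some lattice, with commuting elements adjacent. Each vertex has
a power in $\Gamma$. It therefore suffices to find a component whose
stabilizer $\Sigma$ under conjugation is $\Sp(V_\Q)$. Note that $\Sigma$
contains the centralizer of each vertex of the component.

Write $V_\Q=\Q^2\otimes\Q^g=V_1\oplus\dots\oplus V_g$, where $\Q^g$ carries
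the form $x_1^2-2x_2^2-\dots-2x_g^2$. Take the component of $h\otimes1$, with
$h\in\SL_2(\Z)$ hyperbolic. For $i>1$, let $h_i$ act on $V_1\oplus V_i$ by
$1\otimes\left(\begin{smallmatrix}3&4\\2&3\end{smallmatrix}\right)$ and on the
other planes by $h$. It is hyperbolic and commutes with $h\otimes1$. So
$\Sigma$ contains $h_i$, the diagonal $\SL_2(\Q)$ on $V_1\oplus V_i$, and the
element acting by $h$ on any one plane. The normal closure of $h$ in
$\SL_2(\Q)$ is the whole group, so $\Sigma$ contains every $\SL(V_i)$.

The set of vectors all of whose transvections lie in $\Sigma$ is
$\Sigma$-stable and contains each $V_i$. Applying $h_i$ and
$\SL(V_1)\times\SL(V_i)$ shows that it contains $V_1\oplus V_i$. Thus
$\Sigma\supset\Sp(V_1\oplus V_i)$. Together these groups are transitive on
$V_\Q-0$, so $\Sigma$ contains all transvections.
\end{proof}

Put $\Delta=\frac1{2|S|}\sum_{s\in S}(1-s)\in\R[\F]$.

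\begin{lemma}\label{ozawa}
There are $\lambda<1$ and a finite set $\mathcal R\subset\ker(\F\to\Gamma)$
such that, if $\f$ is an $\mathcal R$-fixed vector in a unitary representation
of $\F$ and $\f'=(1-\Delta)\f$, then
$\langle\Delta\f',\f'\rangle\le\lambda\langle\Delta\f,\f\rangle$.
\end{lemma}
\begin{proof}
Since $\Gamma$ has property (T), $\Delta^2-c\Delta$ is a finite sum of
hermitian squares in $\R[\Gamma]$ for some $c>0$~\cite{Oz}. Lift this identity
to $\R[\F]$. The error is a combination of finitely many differences $w-w'$ of
words with the same image. Let $\mathcal R$ consist of the words $w'^{-1}w$.
Then $\|\Delta\f\|^2\ge c\langle\Delta\f,\f\rangle$. Now use
$\Delta(1-\Delta)^2\le\Delta-\Delta^2$.
\end{proof}

\subsection{Theta functions}
Let $k$ be a positive even integer. For functions of $\xi\in\R^g$, put
\begin{align*}
 \phi_\tau(\xi)&=(2k)^{g/4}(\det\Im\tau)^{1/4}e^{\pi ik\xi^t\tau\xi},\\
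 W(a,b)f(\xi)&=e^{2\pi ik\xi\cdot b+\pi ika\cdot b}f(\xi+a),\\
 \Theta f&=\Bigl(k^{-g/2}\textstyle\sum_{\xi\in m/k+\Z^g}f(\xi)\Bigr)_{m\in(\Z/k)^g}.
\end{align*}
Then $\|\phi_\tau\|=1$, and $W$ is a projective unitary representation of $V$
with $\Theta W(l)=\Theta$ for $l\in\Lambda$. Poisson summation gives
\begin{equation}\label{poisson}
   \langle\Theta f,\Theta f'\rangle=\sum_{l\in\Lambda}\langle W(l)f,f'\rangle .
\end{equation}

The vector $e(v)=\Theta W(v)\phi_\tau$ is a constant times
$(\det\Im\tau)^{1/4}e^{\pi ika\cdot z}$ times the holomorphic vector of theta
functions of level $k$ at $(z,\tau)$. By the theta transformation
formula~\cite{Ig}, a change of symplectic basis or of the lift $v$ alters it
by a constant unitary matrix and a scalar of modulus $1$.

Let $\H_0(\tau)=\C\phi_\tau$. Let $\H_1(\tau)$ and $\H_{\le2}(\tau)$ consist of
the products of $\phi_\tau$ with linear forms, and with polynomials of degree
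at most $2$, respectively. For unit vectors $f,f'\in\H_{\le2}(\tau)$,
\begin{equation}\label{decay}
   |\langle W(v)f,f'\rangle|\ll e^{-ck\|v\|^2},
\end{equation}
uniformly in $k$ and $\tau$. Indeed, a change of variables reduces this to
$k=1$ and $\tau=i$, where the inner product is a polynomial times
$e^{-\pi\|v\|^2/2}$. The same estimate holds for $f'\in\H_{\le2}(\tau')$ when
$\tau$ and $\tau'$ lie in a fixed compact set.

From now on $\partial=\partial/\partial x$. Norms of projectors, and of
operators built from them, are Hilbert--Schmidt norms. Squared norms of
derivatives are integrated over curves against $\frac i{2\pi}dx\wedge d\bar x$.
Let $\chi\in\H_{\le2}(\tau)$ be the component of $\partial\phi_\tau$ orthogonal
to $\phi_\tau$. It is even, and hence orthogonal to $\H_1(\tau)$. The density
of $\omega$ is $\|\chi\|^2$.

\begin{lemma}\label{degree}
Let $Q_1,\dots,Q_r$ be sections over a finite branched cover $U'$. Let $\Pi$
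be the orthogonal projector onto the holomorphic subbundle generically spanned
by the $e(Q_i)$. Then
$$
   \frac1{[U':U]}\int_{U'}\|\partial\Pi\|^2\le r\,\Omega+k\sum_i\hat h(Q_i).
$$
\end{lemma}
\begin{proof}
Discarding sections, assume that the $e(Q_i)$ are generically independent. The
logarithm $\Phi$ of their Gram determinant is single valued. For a holomorphic
frame, $dd^c$ of the logarithm of the Gram determinant has density
$\|\partial\Pi\|^2$. Taking account of the scalar factors and of the zeros,
$$
   dd^c\Phi\ge\|\partial\Pi\|^2\tfrac i{2\pi}dx\wedge d\bar x
      -r\omega-k\sum_iQ_i^*\beta .
$$
The negative terms are integrable. So near a puncture, the derivative of the
circular mean of $\Phi$ with respect to the depth has a limit in
$(-\infty,\infty]$. By Hadamard's inequality and \eqref{poisson},
$\Phi\le O(\log\mathrm{depth})$, so this limit is at most $0$. Stokes' theorem
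gives $\int_{U'}dd^c\Phi\le0$. Now apply \eqref{height}.
\end{proof}

Let $\sigma$ be a horizontal segment in a chart of $U$. Divide it into $n$
intervals of length $h$ with endpoints $x^0,\dots,x^n$. For $d=0,1$ put
$$
 \mathcal E_d(\sigma)=\liminf_{n\to\infty}\ \inf\ \frac1h\sum_{l<n}
    \bigl(1-|\langle\zeta_l,\zeta_{l+1}\rangle|^2\bigr),
$$
where the infimum is over unit vectors $\zeta_l\in\H_d(\tau(x^l))$. By
rescaling $\xi$, these infima do not depend on $k$.

\begin{lemma}\label{energy}
We have $\mathcal E_1(\sigma)>\mathcal E_0(\sigma)=\int_\sigma\|\chi\|^2|dx|$.
\end{lemma}
\begin{proof}
For $d=0$ the sums converge to the stated integral by Taylor's formula. For
$d=1$, interpolate the projectors $\zeta_l\zeta_l^*$ linearly and pass to a
weak limit in the Sobolev space $H^1$. We obtain an $H^1$ path of unit vectors
$\zeta\in\H_1(\tau)$ with $\langle\zeta',\zeta\rangle=0$ and
$\int_\sigma\|\zeta'\|^2\le\mathcal E_1(\sigma)$.

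Take $k=1$. For $v=(a,b)\in V_\C$ let
$D_v=a\cdot\nabla_\xi+2\pi i\,b\cdot\xi$. These operators have scalar
commutators, and $D_v^*=-D_{\bar v}$. Moreover $D_v\phi_\tau=0$ exactly when
$v$ lies in $F^0=\{\tau a+b=0\}$.

Choose the phase of $\phi=\phi_\tau$ so that $\phi'\perp\phi$. Then
$\|\phi'\|=\|\chi\|$. Write $\zeta=D_v\phi$ with $\bar v\in F^0$, so that
$D_v^*\phi=0$ and $[D_v^*,D_v]=1$. Differentiating gives
$D_v^*\phi'=-D_{v'}^*\phi$. The two terms of $\zeta'=D_{v'}\phi+D_v\phi'$ are
orthogonal, and therefore
$$
   \|\zeta'\|^2=\|\chi\|^2+\|D_{v'}\phi\|^2+\|D_{v'}^*\phi\|^2 .
$$
If $\mathcal E_1\le\mathcal E_0$, then $v'\in F^0\cap\bar F^0=0$. The nonzero
flat vector $\bar v$ then lies in $F^0$ along $\sigma$. By analytic
continuation, so does its whole $\Gamma$-orbit. This contradicts the
irreducibility of $V_\C$.
\end{proof}

\section{Limit Measures}
We now prove Theorem~\ref{rigid}. Put $Z=Y\times T$ and
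$\ell=\exp\sqrt{\log N}$. We alternate two operations. The first improves the
accuracy $\eta$, and the second reduces the exceptional mass $\kappa$.
Throughout, $N$ is large and all constants are independent of $Y$ and $\mu$.
The letter $c$ denotes positive constants.

Let $\mu$ be as in Theorem~\ref{rigid}, and write it as the law of a step
function $\nu:X=[0,1)\to Z$. Realize the coupling for each free generator by
an interval exchange. This gives a measure preserving action of $\F$ on $X$
with
\begin{equation}\label{edge}
   \dist(\nu(sp),s\nu(p))\ll\eta\qquad(s\in S)
\end{equation}
outside a set of measure $O(N^{-\e})$. In this section, \emph{almost all}
means outside a set of measure $O(N^{-c})$.

Put $d(p,q)=\dist(\nu(p),\nu(q))$ and $m(p,\rho)=\P\{q:d(p,q)\le\rho\}$. For
any measurable $X'\subset X$,
\begin{equation}\label{density}
   \int_X\frac{\P\{q\in X':d(p,q)\le\rho\}}{m(p,\rho)}\,dp\ll\P(X').
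\end{equation}
To see this, fix $q$ and cover the $\rho$-ball about $\nu(q)$ by $O(1)$ sets
of diameter $\rho$.

Apply Lemma~\ref{walk} with $L\asymp N^{\e/20}$, and put $r=L^4\eta$. For each
value of $w$, we have $\dist(\nu(wp),\g\nu(p))\ll L\eta$ on a set $X_w$ whose
complement has measure $O(N^{-\e}\log N)$.

\begin{lemma}\label{doubling}
Almost all $p$ satisfy $m(p,L^{3/2}r)\le L^{1/3}m(p,L^{-3/2}r)$.
\end{lemma}
\begin{proof}
Let $r/L\le\rho\le L^{3/2}r$. Give each fiber of $Z$ Haar measure $1$, and
define a unit vector in $L^2(Z)$ by
$$
   G(z)=\bigl(\mu(B(z,2\rho))/\vol B(z,2\rho)\bigr)^{1/2}.
$$
Its projection to the functions constant on fibers has squared norm
$\ll N\rho^{2g}\ll L^{-g}$, by Cauchy--Schwarz. The orthogonal complement of
those functions is $\ell^2(Y\times(\Lambda-0))$. There the symmetric operator
$\E\,\g$ has norm at most $L^{-g+0.01}$, by \eqref{contract} and Schur's test.
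Hence
\begin{equation}\label{upper}
   \E\langle G,G\circ\g\rangle\ll L^{-g+0.01}.
\end{equation}

Let $Q=\{u:\|u\|,\|\g u\|\le\rho/2\}$. At most $g$ singular values of $\g$
exceed $1$, so $\vol Q\gg L^{-g}\rho^{2g}$. Put
$n(z)=\P\{p\in X_w:\nu(p)\in z+Q\}$. Then $\mu(B(\g z,2\rho))\ge n(z)$. Writing
$\sqrt n=n/\sqrt n$ and using Fubini's theorem, we find
$$
   \langle G,G\circ\g\rangle\gg L^{-g}\int_{X_w}
      \Bigl(\frac{m(p,\rho)}{\mu(\nu(p)+2Q)}\Bigr)^{1/2}dp .
$$
By \eqref{upper} and Markov's inequality, almost all $(p,w)$ satisfy
$m(p,\rho)\le L^{0.04}\mu(\nu(p)+2Q)$.

On the other hand, \eqref{contract} shows that a vector of length at least
$\rho/\sqrt L$ lies in $2Q$ with probability at most $L^{-0.99}$. So almost
all $(p,w)$ satisfy
$$
   \mu(\nu(p)+2Q)\le m(p,\rho/\sqrt L)+L^{-0.98}m(p,\rho).
$$
Hence $m(p,\rho)\le2L^{0.04}m(p,\rho/\sqrt L)$ for almost all $p$. Apply this
at six successive radii.
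\end{proof}

Let $C_0=2\max_{s\in S}\|s\|$.

\begin{lemma}\label{gap}
There is a set $X_1$, containing almost all points, in which no two points
satisfy $r\le d(p,q)\le C_0r$.
\end{lemma}
\begin{proof}
Put
$$
   b(p)=\P\{q:r/3<d(p,q)\le2C_0r\}/m(p,r/3)
$$
and $X_1=\{b<1\}$. If $p,q\in X_1$ and $r\le d(p,q)\le C_0r$, then the
$r/3$-ball about each point lies in the annulus about the other. Each of
$m(p,r/3)$ and $m(q,r/3)$ would then be smaller than the other.

It remains to show that $X_1$ is large. Let $X'_w$ consist of the $p\in X_w$
such that $p$ and $wp$ satisfy Lemma~\ref{doubling} and
$m(wp,L^{-3/2}r)\le2m(p,r/3)$. Almost all $p$ lie in $X'_w$. Indeed, by
\eqref{density}, for almost all $p$ at least half of the points within
$L^{-3/2}r$ of $wp$ have the form $wq$ with $q\in X_w$. Such $q$ satisfy
$d(p,q)\le r/3$.

We bound $\E\int_{X'_w}b(p)\,dp$ by dividing the pairs $(p,q)$ into three
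classes. Write $\nu(q)=\nu(p)+u$ with $r/3<\|u\|\le2C_0r$.
\begin{itemize}
\item[(a)] Pairs with $q\notin X_w$ contribute $O(L^{1/3}N^{-\e}\log N)$, by
\eqref{density}.
\item[(b)] By \eqref{contract}, $\|\g u\|\le r$ has probability $O(1/L)$. Such
pairs contribute $O(L^{-2/3})$.
\item[(c)] For the other pairs, $\nu(wq)=\nu(wp)+u'$ with
$r/2\le\|u'\|\le L^{3/2}r$ and $\|\g^{-1}u'\|\ll r$. Change variables to
$(wp,wq)$, bound $1/m(p,r/3)$ by $2/m(wp,L^{-3/2}r)$, and apply
\eqref{contract} to $\g^{-1}$. The contribution is again $O(L^{-2/3})$.
\end{itemize}
Markov's inequality completes the proof.
\end{proof}

\begin{theorem}\label{shadow}
The measure $\mu$ is $(C\eta,N^{-c})$-close to an
$(e^{-c\ell},N^{-c})$-invariant probability measure $\mu_1$ of size $N$ whose
support is $1/N$-separated.
\end{theorem}
\begin{proof}
Shrink $X_1$ so that \eqref{edge} holds on it. If $p,q,sp,sq\in X_1$, then
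Lemma~\ref{gap} gives
\begin{equation}\label{stay}
   d(p,q)\le r\quad\Longrightarrow\quad d(sp,sq)\le r .
\end{equation}
Since $\ell=N^{o(1)}$, almost all points are sent into $X_1$ by every one of
$\ell^{O(1)}$ prescribed words. Let $v,v'$ be fixed words with the same image
in $\Gamma$, and let $w_1,w_2$ have length $O(\ell)$. By \eqref{edge} and
\eqref{stay},
\begin{equation}\label{relation}
   d(w_2vw_1p,\,w_2v'w_1p)\le r\quad\text{for almost all }p .
\end{equation}

Fix a hyperbolic $\g\in\Gamma$ with lift $w$. Say that $f:X\to Z$
\emph{shadows} $\g$ if almost all $p$ satisfy
$$
   \dist(\g^if(p),\nu(w^ip))\le N^{-c}\qquad(|i|\le c\ell).
$$
By $|i|$ applications of \eqref{relation}, this does not depend on the lift.
The shadowing lemma for hyperbolic toral automorphisms provides such an $f$,
with error $O(\eta)$. Write $f\equiv f'$ if $\dist(f(p),f'(p))\le e^{-c\ell}$
for almost all $p$. Two $\g$-orbits that stay close for $|i|\le c\ell$ are
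exponentially close at $i=0$. So any two maps that shadow $\g$ satisfy
$f\equiv f'$.

Suppose that $f$ shadows $\g$, and fix $h\in\Gamma$ with lift $v$. Then
$p\mapsto h^{-1}f(vp)$ shadows $h^{-1}\g h$. If $h$ commutes with $\g$, it
follows that $f\circ v\equiv hf$. If $h$ is also hyperbolic, iterating this
relation $c\ell$ times, for a smaller $c$, shows that $f$ shadows $h$.

Now let $f$ shadow the element $\g_0$ of Lemma~\ref{chain}, with error
$O(\eta)$. Moving along a chain, we see that $f$ shadows $s^{-1}\g_0s$. Hence
$f\circ s\equiv sf$ for all $s\in S$.

Finally, discard all the exceptional points met above. On the remaining set,
$d\le r$ is an equivalence relation with at most $N$ classes over each point
of $Y$. By \eqref{stay}, equivalent points have close pseudo-orbits, so their
images under $f$ are $e^{-c\ell}$-close. Replace $f$ on each class by one of
its values, and let $\mu_1$ be the normalized law. Distinct values are at
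least $C_0r-O(\eta)\ge1/N$ apart.
\end{proof}

\begin{theorem}\label{average}
There is $C_*\ge4g$, depending only on $\Gamma$ and $S$, such that $\mu_1$ is
$(N^{-1},N^{-c})$-close to an $(N^{-C_*},N^{-1/2})$-invariant probability
measure of size $N^{C_*}$.
\end{theorem}
\begin{proof}
We work with finitely supported functions $\f\ge0$ on $Z$ of $\ell^2$-norm at
most $1$. The word \emph{mass} refers to $\f^2$. Say that $\f$ has \emph{defect
$\kappa$ at scale $\alpha$} if, for each $s\in S$, there is a permutation
$\pi_s$ of the set $Z$ such that
$$
   \|\pi_{s*}\f-\f\|\le\kappa,\qquad
   \dist(\pi_sz,sz)\le\alpha\quad(z\in\supp\f).
$$
It suffices to define $\pi_s$ as an injection on $\supp\f$. Since $\supp\mu_1$
is separated, $\sqrt{\mu_1}$ has defect $N^{-c}$ at scale $e^{-c\ell}$.

For a word $w$, let $\pi_w$ be the corresponding product. Call $z\in\supp\f$
\emph{safe along $w$} if $\f(\pi_{w'}z)\ge\f(z)/2$ for every right factor $w'$
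of $w$. The unsafe points have mass $O(|w|^3\kappa^2)$.

Put $n=\log N$. Suppose that $\f$ has size $N^{C_*}$ and defect $\kappa\ge1/N$
at a scale $\alpha\le e^{-\sqrt\ell}$. The next three steps divide the defect
by $n$.

\smallskip
\emph{Step 1: separating the support.} Apply Lemma~\ref{walk} with a new value
$L\asymp N^{C_*+2}$. Consider points $z,z'$, safe along $w$, whose difference
$u$ satisfies $L^3\alpha\le\|u\|\le L^{-2}$. Their images under $\pi_w$ differ
by $u'=\g u+O(L\alpha)$. So either $\|\g u\|\le2\|u\|$ or
$\|\g^{-1}u'\|\le\|u'\|$.

Apply \eqref{contract} to the pairs $(z,z')$ in the first case. In the second
case apply it to the pairs $(\pi_wz,\pi_wz')$, using $\f(z)\le2\f(\pi_wz)$. The
sum of $\f(z)^2$ over all these pairs then has expectation
$O(N^{C_*}/L)=O(\kappa^2)$. Fix a word for which this bound holds. Delete
these points $z$ and the unsafe points. This changes $\f$ by
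$O(n^{3/2}\kappa)$.

The remaining points form clusters of diameter less than $L^3\alpha$, more than
$L^{-2}$ apart. Move the mass of each cluster to one of its points. Each
$\pi_s$ induces a partial injection on clusters. By the triangle inequality in
$\ell^2$ of each cluster, the resulting function $\f_1$ has defect
$\kappa_1\ll n^{3/2}\kappa$ at scale $\alpha_1=L^4\alpha$.

\smallskip
\emph{Step 2: making the relations exact.} Let $m=\lceil C_1\log n\rceil$, with
$C_1$ chosen so that $\lambda^m\le n^{-6}$. Put
$$
   M=m+1+\max_{w\in\mathcal R}|w|,\qquad r_i=C_0^{4Mi}\alpha_1 .
$$
Call $z\in\supp\f_1$ \emph{$i$-ambiguous} if $r_i<\dist(wz,z')\le r_{i+1}$ for
some $z'\in\supp\f_1$ and some word with $|w|\le2M$. We consider only indices
$1\le i\le n^{O(1)}$, so $r_{i+1}<L^{-2}/2$. Thus $z$ and $w$ determine $z'$.

A point that is safe for $\f_1$ along all these words is never ambiguous,
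since then $z'=\pi_wz$ is within $r_1$ of $wz$. There are $n^{O(1)}$ such
words. So the other points have mass $n^{O(1)}\kappa_1^2$, and each is
ambiguous for $n^{O(1)}$ indices. Hence, for some $i\le n^{O(1)}$, the
$i$-ambiguous points have mass at most $\kappa_1^2$. Delete them to obtain
$\f_2$, which has defect $3\kappa_1$.

For $z,z'\in\supp\f_2$ and $|w|,|w'|\le M$, the distance from $wz$ to $w'z'$ is
at most $C_0^Mr_i$ if $\dist(w'^{-1}wz,z')\le r_i$. Otherwise it is at least
$C_0^{3M}r_i$. The first alternative therefore defines an equivalence relation
on these points. For each free generator $s$, the rule $[wz]\mapsto[swz]$ for
$|w|,|sw|\le M$ is a well defined partial injection on the finite set of
classes. Extend it to a permutation. We obtain an action of $\F$ on the
classes, with $w[z]=[wz]$ for $|w|\le M$.

\smallskip
\emph{Step 3: averaging.} Regard $\f_2$ as a function on classes. Then
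$\|s\f_2-\f_2\|\le3\kappa_1$, and $\mathcal R$ fixes $(1-\Delta)^l\f_2$ for all
$l\le m$. By Lemma~\ref{ozawa}, the function $\f_3=(1-\Delta)^m\f_2\ge0$
satisfies
$$
   \|s\f_3-\f_3\|\ll n^{-3}\kappa_1,\qquad \|\f_3-\f_2\|\ll m\kappa_1 .
$$
Place the value of $\f_3$ on each class at a point of that class. Then $\f_3$
has defect $\kappa/n$ at scale $r_{i+1}\le\alpha\exp(n^{O(1)})$. The size has
grown by a factor of at most $(|S|+1)^m\le n^{C_2}$, where $C_2$ does not
depend on $C_*$.

\smallskip
Start from $\sqrt{\mu_1}$ and repeat these steps until the defect is less than
$1/N$. This takes at most $1+n/\log n$ rounds. The size stays below
$N^{1+2C_2}$, so we may take $C_*=\max(1+2C_2,4g)$. The scale stays below
$e^{-\sqrt\ell}$, because $\ell$ exceeds every fixed power of $n$. Apart from
moving mass a total distance less than $1/N$, we have changed the function by
$O(n^2N^{-c})$ in norm. The normalized square of the final function is the
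required measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Theorems~\ref{shadow} and~\ref{average} produce a measure that again satisfies
the hypotheses of Theorem~\ref{rigid}, with $N^{C_*}$ in place of $N$ and
$1/(2C_*)$ in place of $\e$. Iterate, with $N_i=N^{C_*^i}$. The first two
measures are $(C\eta,N^{-c})$-close. For $i\ge1$, the $i$-th measure and its
successor are $(N_i^{-1/(2g)},N_i^{-c})$-close, with $c$ independent of $i$.
These errors sum to $O(\eta)$ and $O(N^{-c})$. The measures therefore converge
weakly on the compact space $Z$. The limit is invariant and is close to $\mu$
as asserted.
\end{proof}

\section{Lower Bound for the Height}
We now prove Theorem~\ref{main}. If it fails, then for some small $\e>0$ there
is a sequence of numbers $N\to\infty$, each with a non-torsion point $P$, such
that
$$
   D(P)\le N,\qquad \hat h(P)\le\delta^2N^{-25\e},\qquad\delta=N^{-1/(2g)} .
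$$
Pass to a subsequence with $\sum N^{-\e}<\infty$. Put $\eta=\delta N^{-7\e}$,
$\rho=\delta N^{-\e}$ and $\theta=\e/2$. Choose an even integer
$k\sim\delta^{-2}N^{8\e}$. Then
\begin{equation}\label{scales}
   k\hat h(P)\to0,\qquad k\eta^2\to0,\qquad k\rho^2\sim N^{6\e}.
\end{equation}

Choose $q$ such that $P$ has degree $D(P)$ over $K_q=K(A[q])$. Let $U_q\to U$
be the \'etale cover with function field $K_q$, and let $U_P\to U_q$ be the
cover with function field $K_q(P)$. Let $\beta_N$ be the push-forward of
$P^*\beta$ to $U$, divided by $[U_P:U]$. By \eqref{height}, the form
$\sum_N\delta^{-2}N^{24\e}\beta_N$ is integrable.

Call a path \emph{regular} if it is piecewise linear in charts, the density of
this form is integrable along it, and it avoids the countably many points over
which some $U_P$ is branched or some $P$ takes a torsion value. Along a fixed
regular path, a random branch of $P$ deviates from flat transport by
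$O(\delta N^{-12\e})$ in root mean square. The deviation therefore exceeds
$\eta$ with probability $O(N^{-10\e})$.

By Fubini's theorem, almost every pair of points in a coordinate disk is
joined by a regular segment. So one class of points of the universal cover,
mutually joined by regular paths, has full measure. This class is stable under
deck transformations. Choose the base point $x_0$ in its image. Then every
element of $\F=\pi_1(U,x_0)$ is represented by a regular loop. Moreover,
almost every point of $U$, and almost every horizontal segment of a coordinate
rectangle, lies on a regular path from $x_0$.

Let $X\to Y$ be the fibers of $U_P\to U_q$ over $x_0$. Then $Y$ is a transitive
$\Gamma$-set, and $P$ defines a map $\nu:X\to Y\times T$. The law of $\nu$ has
size $N$ and is $(\eta,N^{-7\e})$-invariant. Theorem~\ref{rigid} gives an
invariant measure $\mu'$ nearby. Both measures have uniform marginal on $Y$.
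So there is a random triple $(y,p,t)$, where $p\in X$ is uniform and lies over
$y$, the pair $(y,t)$ has law $\mu'$, and $\dist(\nu(p),(y,t))\ll\eta$ with
probability $1-o(1)$.

Draw $y$ uniformly. Then draw conditionally independent copies $(p_i,t_i)$ of
$(p,t)$.

\begin{lemma}\label{sample}
After passing to a subsequence, there are an integer $1\le j\le N$ and a
$\Gamma$-invariant set $\T\subset Y\times T$, with $J\le jN^{3\theta}$ points
in each fiber $\T_y$, such that:
\begin{itemize}
\item[(a)] $\P(t_1\in\T_y)$ tends to a limit $a>0$;
\item[(b)] the expected number of points of $\T_y$ within $\rho$ of another
point of $\T_y$ is $o(j)$;
\item[(c)] with probability $1-o(1)$, the point $t_1$ is more than $\rho$ away
from $t_2,\dots,t_j$ and from $\T_y-\{t_1\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Given two invariant measures on $Y\times T$, the difference of conditionally
independent points over a uniform $y$ has an invariant law on $T$. By
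Lemma~\ref{pairs}, the two points are distinct and within distance $r$ with
probability $O(r^{2g})$.

Let $m(y,t)$ be the conditional mass of the point $t$ for $\mu'$, given $y$.
This function is invariant. Let $a'$ be the measure of $\{m<N^{-1-\theta'}\}$,
for a fixed $\theta'>0$. All but $o(1)$ of this measure lies in $N$ balls of
radius $O(\eta)$ in each fiber. By Cauchy--Schwarz and the previous paragraph,
$$
   (a'-o(1))^2/N\le N^{-1-\theta'}+O(\eta^{2g}),
$$
so $a'\to0$. Along a subsequence, the law of $-\log m/\log N$ therefore
converges to a probability measure on $[0,1]$. Let $b$ be the minimum of its
support, and put
$$
   \T=\{m\ge N^{-b-\theta}\},\qquad j=\lceil N^{b-2\theta}\rceil .
$$

Then $J\le N^{b+\theta}$, and (a) holds along a further subsequence. The
expectation in (b) is $\ll\rho^{2g}J^2\le jN^{4\theta-2g\e}$. For (c), we have
$m(y,t_1)\le N^{-b+\theta}$ with probability $1-o(1)$. In that case another
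$t_i$ equals $t_1$ with probability at most
$(j-1)N^{-b+\theta}\le N^{-\theta}$. A distinct nearby point occurs with
probability $O((j+J)\rho^{2g})=o(1)$.
\end{proof}

A point of $\T_y$ is fixed by a hyperbolic element, so it is torsion. Thus
$\T$ is a set of $J$ torsion points of $A$, stable under conjugation over
$K_q$. Let $P_1,\dots,P_j$ be independent uniform conjugates of $P$ over $K_q$.
Let $U'\to U$ be a Galois cover over which $K_q$, the points of $\T$ and all
conjugates of $P$ are defined.

Let $\Pi_0$ and $\Pi$ be the projectors of Lemma~\ref{degree} for $\T$ and for
$\T\cup\{P_1,\dots,P_j\}$, and put $\Pi'=\Pi-\Pi_0$. At $x\in U$, the symbol
$\E$ averages over the $P_i$ and over the points of $U'$ above $x$. We shall
estimate
$$
   I_N=\frac1j\int_U\E\,\|\partial\Pi'\|^2
$$
in two ways.

Continuation along a path from $x_0$ to $x$ identifies the branches $P_i$ with
the random points $p_i$. It also transports $\T_y$ and the $t_i$ to $A_x$. Let
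$\T^\circ$ be $\T_y$ without the points counted in Lemma~\ref{sample}(b). On a
fixed regular path, call $i$ \emph{typical} if $t_i$ is isolated as in
Lemma~\ref{sample}(c) and $P_i$ stays within $O(\eta)$ of $t_i$ along the path.
Each index is typical with probability $1-o(1)$.

By \eqref{poisson}, \eqref{decay} and \eqref{scales}, the maps $\Theta W(t)$
attached to $\rho$-separated points $t$ are isometries on $\H_{\le2}(\tau)$
with mutually orthogonal images, up to errors $O(N^{-20})$. This holds
uniformly for paths that distort the Hodge norm by at most $N^{4\theta}$. It
also holds for vectors taken at two points of a fixed path. We use this
\emph{almost orthogonality} repeatedly.

\begin{lemma}\label{model}
Let $x$ lie on a fixed regular path from $x_0$. For typical $i$ there are unit
vectors $\zeta_i$, in $\H_1(\tau)$ if $t_i\in\T_y$ and in $\H_0(\tau)$
otherwise, such that the vectors $u_i=\Theta W(t_i)\zeta_i$ satisfy
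$$
  \E\Bigl\|\Pi_0-\sum_{t\in\T^\circ}e(t)e(t)^*\Bigr\|^2=o(j),\qquad
  \E\Bigl\|\Pi'-\sum_{i\ \mathrm{typical}}u_iu_i^*\Bigr\|^2=o(j).
$$
\end{lemma}
\begin{proof}
The first estimate follows from Lemma~\ref{sample}(b), since $\Pi_0$ has rank
at most $J$.

For typical $i$, write $P_i=t_i+v$ at $x$, so that $k\|v\|^2=o(1)$. If
$t_i\notin\T_y$, take $\zeta_i=\phi_\tau$. Then $u_i$ is within $o(1)$ of a
multiple of $e(P_i)$. If $t_i\in\T_y$, then $v\ne0$ because the path is
regular. Taylor's formula for $W(v)$, with integral remainder, gives
$$
   \Theta W(t_i)W(v)\phi_\tau-e(t_i)
     =\sqrt{\pi k}\,\|v\|\,\Theta W(t_i)\zeta_i+O(k\|v\|^2)
$$
for a unit vector $\zeta_i\in\H_1(\tau)$. In both cases $u_i$ is within $o(1)$
of the image of $\Pi$.

The $u_i$ and the $e(t)$ for $t\in\T^\circ$ form an almost orthonormal family.
Let $\Pi_1$ project onto its span. Then
$\operatorname{tr}\Pi\Pi_1\ge\operatorname{rank}\Pi_1-o(j)$. The expected rank
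of $\Pi_1$ is $J+j-o(j)$, while $\operatorname{rank}\Pi\le J+j$. Hence
$\E\|\Pi-\Pi_1\|^2=o(j)$, and the second estimate follows.
\end{proof}

\begin{lemma}\label{above}
We have $\limsup I_N\le\Omega$.
\end{lemma}
\begin{proof}
Put $R=N^{4\theta}$ and $\chi_t=\Theta W(t)\chi$. Torsion sections are flat, so
$$
   (1-\Pi)(\partial\Pi_0)e(t)=(1-\Pi)\chi_t .
$$
On $U(R)$, almost orthogonality therefore gives
$$
   \|(1-\Pi)\partial\Pi_0\|^2\ge(|\T^\circ|-o(1))\|\chi\|^2
      -\sum_{t\in\T^\circ}\|\Pi\chi_t\|^2 .
$$
The $\chi_t$ are almost orthogonal to each other and to the $e(t')$ with
$t'\in\T^\circ$. The latter vectors span a subspace of codimension at most
$j+J-|\T^\circ|$ in the image of $\Pi$. By Bessel's inequality, the last sum
has expectation $O(j)\|\chi\|^2$, uniformly on $U(R)$.

The $\chi_t$ are also almost orthogonal to the $u_i$, because
$\chi\perp\H_1(\tau)$. By Lemma~\ref{model}, the expectation is therefore
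$o(j)\|\chi\|^2$ at almost every fixed $x$. Dominated convergence, together
with $J\int_{U-U(R)}\omega=o(j)$, now gives
\begin{equation}\label{saturate}
   \int_U\E\|(1-\Pi)\partial\Pi_0\|^2\ge J\Omega-o(j).
\end{equation}

The images of $\Pi_0$ and $\Pi$ are nested holomorphic subbundles. So
$\partial\Pi=(1-\Pi)(\partial\Pi)\Pi$, likewise for $\Pi_0$, and
$(\partial\Pi)\Pi_0=(1-\Pi)\partial\Pi_0$. It follows that
$$
   \|\partial\Pi'\|^2=\|\partial\Pi\|^2+\|\partial\Pi_0\|^2
      -2\|(1-\Pi)\partial\Pi_0\|^2 .
$$
By Lemma~\ref{degree} and \eqref{saturate},
$$
   jI_N\le(J+j)\Omega+jk\hat h(P)+J\Omega-2J\Omega+o(j)=j\Omega+o(j).
   \qedhere
$$
\end{proof}

To finish, let $\sigma$ be a horizontal segment on a regular path from $x_0$.
Divide it into a fixed number of intervals $[x^l,x^{l+1}]$ of length $h$. The
operators $\partial\Pi'$ and $\bar\partial\Pi'$ occupy different blocks for the
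decomposition $1=\Pi_0+\Pi'+(1-\Pi)$. So the derivative of $\Pi'$ along
$\sigma$ has squared norm $2\|\partial\Pi'\|^2$. By Cauchy--Schwarz,
Lemma~\ref{model} and almost orthogonality,
\begin{align*}
  \int_\sigma\E\|\partial\Pi'\|^2|dx|
   &\ge\frac1{2h}\sum_l\E\|\Pi'(x^{l+1})-\Pi'(x^l)\|^2\\
   &=\E\sum_{i\ \mathrm{typical}}\frac1h\sum_l
      \bigl(1-|\langle\zeta_i(x^l),\zeta_i(x^{l+1})\rangle|^2\bigr)+o(j).
\end{align*}
Let $N\to\infty$, and then let $h\to0$. By Lemmas~\ref{sample}(a)
and~\ref{energy},
$$
  \liminf_N\frac1j\int_\sigma\E\|\partial\Pi'\|^2|dx|
   \ge(1-a)\mathcal E_0(\sigma)+a\,\mathcal E_1(\sigma)
   >\int_\sigma\|\chi\|^2|dx| .
$$
Cover $U$, up to a null set, by countably many disjoint coordinate rectangles.
Integrate this inequality over their horizontal segments. Fatou's lemma gives
$\liminf I_N>\Omega$, contrary to Lemma~\ref{above}. This proves
Theorem~\ref{main}. \qed

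\end{document}
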